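\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\spent}{\mathrm{spent}}
\newcommand{\pparagraph}[1]{\bigskip\noindent{\bf #1}}

\title{Tardos's conjecture for interactive and quantum proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

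\begin{document}
\maketitle

\begin{abstract}
Suppose that a function is defined on all but an $\eps$-fraction of a product space, and that its value, whichever it is, can be proved to a verifier who makes $T$ queries. Can it be computed on most inputs with $\poly(T)$ queries and no prover? For $\mathsf{NP}$-style proofs this is Tardos's conjecture, proved by Smyth. For a quantum verifier who receives no proof it is a form of the Aaronson--Ambainis conjecture, recently proved by Turturean. Neither result covers many-round interactive proofs or quantum witnesses.

We show that the answer is yes for all of these proof systems, including those with several entangled provers. A greedy deterministic strategy achieves error $8\eps+\eta$ with $O(T^3\log(T/\eta))$ queries if the verifiers are classical, and with $O(T^6\log(T/\eta))$ queries if they are quantum. It follows that in the query model a random oracle yields no language in $\mathsf{IP}\cap\mathsf{coIP}$, $\mathsf{QMA}\cap\mathsf{coQMA}$, or $\mathsf{MIP}^*\cap\mathsf{coMIP}^*$ that is hard on average at all large lengths.

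Finally, we show that the linear dependence of the error on $\eps$ is optimal.
\end{abstract}

\section{Introduction}

We study whether a function that is easy to {\sl verify} on most inputs is easy to {\sl compute} on most inputs, a question that goes back to Tardos~\cite{Tar89}. Let $\Omega=\Omega_1\times\cdots\times\Omega_n$ be a finite set with a product distribution $\mu$ of full support. Two verifiers $V_0$ and $V_1$ each make at most $T$ queries to an unknown $x\in\Omega$. A verifier may be classical or quantum. It may exchange any number of messages, of any length, with any number of provers, who know $x$ and may share entanglement. Let $\val_b(x)$ be the supremum of the acceptance probability of $V_b$ over the provers' strategies. The verifiers define a partial function $f:\Omega\to\{0,1,*\}$ by
\[
f(x)=b \quad\text{if}\quad \val_b(x)\ge\tfrac23 \ \text{ and }\ \val_{1-b}(x)\le\tfrac13 ,
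\]
and $f(x)=*$ if this holds for neither $b$. Throughout, $\eps=\Pr[f(\bx)=*]$ for $\bx\sim\mu$.

\begin{question}\label{q:main}
When $\eps$ is small, can $f$ be computed on most inputs with $\poly(T)$ classical queries?
\end{question}

This is the query version of asking whether a random oracle supplies average-case hard languages in $\mathcal C\cap\mathsf{co}\mathcal C$, where $\mathcal C$ is a class defined by proofs. We work in the priced model, in which reading coordinate $i$ costs $c_i>0$. A {\sl strategy} $\calS$ is a deterministic decision tree, and we judge it in two ways:
\begin{itemize}
\item[$\circ$] {\sl Error}: the probability that $f(\bx)\ne *$ and $\calS(\bx)\ne f(\bx)$.
\item[$\circ$] {\sl Cost}: the largest total price that $\calS$ pays on any input.
\end{itemize}
As in~\cite{Tar89}, computation other than queries is free.

\pparagraph{This work: One strategy for every proof system.} Two cases of Question~\ref{q:main} were well-known conjectures. Smyth~\cite{Smy02} settled the case of deterministic verifiers, and Turturean~\cite{Tur26} the case of quantum verifiers without provers. To our knowledge the question was open even for one classical prover with many rounds, and for a single quantum witness.

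We settle it in general. All that we retain from the proof system is the following object. Write $\Delta(x,y)=\{i:x_i\ne y_i\}$ and $\lambda(S)=\sum_{i\in S}\lambda(i)$.

\begin{definition}[Fractional certificate]\label{def:cert}
Let $f(x)=b\in\zo$. A {\sl fractional certificate} for $x$ is a vector $\lambda_x\in\mathbb R^n_{\ge0}$ such that $\lambda_x(\Delta(x,y))\ge1$ for every $y$ with $f(y)=1-b$. Its {\sl size} is $\sum_i\lambda_x(i)$ and its {\sl price} is $\sum_i c_i\lambda_x(i)$. It is {\sl ordinary} if its entries are in $\zo$.
\end{definition}

Up to constant factors, the smallest size is Aaronson's randomized certificate complexity~\cite{Aar08}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $f:\Omega\to\{0,1,*\}$ be undefined with probability $\eps$. Suppose that every $x$ with $f(x)\ne*$ has a fractional certificate of size at most $K$ and price at most $C$, where $K\ge1$. Then for every $\eta\in(0,1)$ there is a strategy with error at most $8\eps+\eta$ and cost at most $80\,K^2C\ln(eK/\eta)$.
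\end{theorem}

The bound does not depend on $n$, on the alphabets, or on $\mu$.

\subsection{Background and motivation}

Start with $\eps=0$ and ordinary certificates. Every $0$-certificate conflicts with every $1$-certificate. Querying a whole $0$-certificate therefore shortens all the $1$-certificates, and $K^2$ queries suffice~\cite{BI87,Tar89}.

Machines with a random oracle need not keep their promise on every oracle, so $\eps$ may be positive~\cite{Tar89,IN88}. Certificates for opposite values may then be disjoint, and the argument breaks down. Smyth repaired it with the dual BKR inequality of Kahn, Saks, and Smyth~\cite{KSS11}. That inequality says that if disjoint pairs of certificates are common, then so are violations of the promise.

The Aaronson--Ambainis conjecture~\cite{AA14} poses a different obstacle: a quantum algorithm can spread its queries thinly over all coordinates. Following a plan of Lovett and Zhang~\cite{LZ23}, its proof~\cite{Tur26,BDST26} uses fractional certificates that are {\sl two-sided}. These control a real-valued function $p$ on the whole cube, through $|p(x)-p(y)|\le\lambda_x(\Delta(x,y))$ for all $y$.

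\pparagraph{Both obstacles at once.} A proof system has thinly spread weights, and it has only one-sided control. If $V_1$ can be convinced at $x$, it can be convinced near $x$. But changing a single coordinate that $V_1$ never reads may create a proof for $V_0$. The dual BKR inequality is of no help, since the supports of the certificates may all equal $[n]$. The results on two-sided certificates do not apply either: their error can be made arbitrarily small, and Claim~\ref{claim:error} shows that ours cannot.

\subsection{Our results}

{\bf The strategy.} Fix a certificate $\lambda_x$ for each $x$ with $f(x)\ne*$. A {\sl restriction} $\alpha$ records the answers received so far. Conditioned on $\alpha$, let $p_0$, $p_1$, and $u$ be the probabilities that $f(\bx)$ equals $0$, $1$, and $*$. If $p_b>0$, the {\sl weight} of an unqueried coordinate $i$ is
\[
w^b_i=\E\big[\lambda_{\bx}(i)\ \big|\ \alpha,\ f(\bx)=b\big].
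\]
Queried coordinates have weight $0$. We call $\alpha$ {\sl settled} if $\min(p_0,p_1)\le 8u$, and {\sl unsettled} otherwise.

\begin{figure}[h]
\centering
\fbox{\begin{minipage}{0.9\linewidth}
\smallskip
Strategy $\calS_B$. Start from the empty restriction $\alpha$ and repeat:
\begin{enumerate}
\item If $\alpha$ is settled, output a value $b$ that maximizes $p_b$.
\item Otherwise, if the price paid so far is at least $B$, output $0$.
\item Otherwise, query an unqueried coordinate that maximizes $w^1_i/c_i$, and add the answer to $\alpha$.
\end{enumerate}
\smallskip
\end{minipage}}
\caption{The greedy strategy with budget $B$.}\label{fig:strategy}
\end{figure}

\pparagraph{Why it makes progress.} Our main technical step is a fractional counterpart of the dual BKR inequality. It says that certificates for opposite values overlap on average, unless the promise fails often.

\begin{lemma}[Overlap lemma]\label{lem:overlap}
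If all certificates have size at most $K$, then $\langle w^0,w^1\rangle\ge 1/(80K)$ at every unsettled restriction.
\end{lemma}

\pparagraph{How far the guarantees can be improved.} We prove two lower bounds, both for unit prices.

\begin{claim}[The error must be linear in $\eps$]\label{claim:error}
For all $\eps\in(0,\frac12)$ and $m\ge1$ there are a product distribution and a function $f$, undefined with probability $\eps$ and with $K=2$, such that every $q$-query strategy has error at least $\eps(\frac12-\frac{2q}{m})$.
\end{claim}

\begin{claim}[The cost must be at least quadratic]\label{claim:cost}
For all $\delta\in(0,1]$ and all large even $n$ there is a function on uniform bits, with $\eps\le\delta$ and $K=\sqrt n/\delta$, such that every strategy with error below $10^{-3}$ makes more than $\delta^2K^2/2$ queries.
\end{claim}

With unit prices $C=K$, so the optimal exponent of $K$ lies between $2$ and $3$. We do not determine it.

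\subsection{Example applications and comparison with prior work}

Our first application answers Question~\ref{q:main}.

\begin{corollary}[Interactive and quantum proofs]\label{cor:proofs}
Let $f$ be defined by two $T$-query verifiers, and let $\eta\in(0,\frac12)$. There is a strategy with error at most $8\eps+\eta$ that makes $O(T^3\log(T/\eta))$ queries if the verifiers are classical, and $O(T^6\log(T/\eta))$ queries in general.
\end{corollary}

Some intermediate cases reduce to known results. Constant-round classical proofs with short messages can be turned into ordinary certificates on most inputs, using~\cite{GS86}. A quantum verifier with a short classical witness can be handled by a union bound over witnesses, using the high-confidence simulation of~\cite{ACT26}. We know of no such reduction for quantum witnesses, or for many rounds, where $\mathsf{IP}$ is not even in the polynomial hierarchy relative to some oracles~\cite{AGH90}.

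For ordinary certificates, Smyth's theorem (in the form quoted in~\cite{AA14}) gives error $\eta$ with $O(K^2/\eta^3)$ queries, provided that $\eps=O(\eta^3)$. Our Theorem~\ref{thm:warmup} gives error $8\eps+\eta$ with $O(K^2\log(K/\eta))$ queries.

For a bounded polynomial of degree $d$, the simulation of~\cite{ACT26} has depth $O(d^6\gamma^{-3}\log^2(2/\eta))$, with accuracy $\gamma$ and failure probability $\eta$; see also~\cite{CKT26}. Corollary~\ref{cor:proofs} has the same exponent $6$ and allows provers. Theorem~\ref{thm:main} also implies the simulation of quantum algorithms, with weaker parameters (Remark~\ref{rem:AA}).

Next let $O:\zo^*\to\zo$ be a uniformly random oracle. Consider two verifiers that, on input $v$, make $\poly(|v|)$ queries of length $\poly(|v|)$. They define a partial function $f_v(O)$, which is undefined with some probability $\eps_v$. Let $G$ be the set of oracles at which every $f_v$ is defined. For $O\in G$ the verifiers define a language, together with its complement. A {\sl polynomial-query algorithm} assigns to each $v$ a decision tree of depth $\poly(|v|)$ over the oracle bits.

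\begin{corollary}[Random oracles]\label{cor:oracle}
There is a polynomial-query algorithm with the following properties.
\begin{enumerate}
\item[(i)] Fix distributions $\mathcal D_\ell$ on $\zo^\ell$ that do not depend on $O$. For almost every $O\in G$, the algorithm's error under $\mathcal D_\ell$ has $\liminf$ equal to $0$ as $\ell\to\infty$.
\item[(ii)] If $\sum_v\eps_v<\infty$, then for almost every $O\in G$ the algorithm is correct on all but finitely many inputs.
\end{enumerate}
\end{corollary}

There are countably many pairs of verifiers. So with probability $1$, part~(i) holds for every language in $\mathsf{IP}\cap\mathsf{coIP}$, $\mathsf{QMA}\cap\mathsf{coQMA}$, and $\mathsf{MIP}^*\cap\mathsf{coMIP}^*$ relative to $O$. Part~(ii) is a worst-case statement, and it relies on the logarithmic dependence on $1/\eta$.

\subsection{Other versions of the question}

For total functions on the cube, $O(K^3)$ queries suffice on every input~\cite{BBCMW01}. Theorem~\ref{thm:main} recovers this exponent on average for functions that are only nearly total.

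Bennett and Gill~\cite{BG81} asked whether $\mathsf P\ne\mathsf{NP}\cap\mathsf{coNP}$ relative to a random oracle in the worst case, and Ghosal et al.~\cite{GIKKLS23} proved this assuming $\mathsf{UP}\not\subseteq\mathsf{RP}$. We do not address that question beyond Corollary~\ref{cor:oracle}(ii). We also make no claim about running time, and Corollary~\ref{cor:oracle}(i) concerns infinitely many lengths rather than all large ones.

\subsection{Relation to~\cite{BLT21} and~\cite{Tur26}}

Our strategy and the plan of its analysis come from the work of Blanc, Lange, and Tan~\cite{BLT21} on priced information. Their strategy queries the coordinate with the most influence per unit price, until a budget runs out. The OSSS inequality~\cite{OSSS05} guarantees a coordinate with a good ratio, and total influence is the potential that pays for it. Querying heavy coordinates also underlies~\cite{Smy02,AA14}. We depart from~\cite{BLT21} in three ways.
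\begin{enumerate}
\item {\sl The benchmark is a proof system.} There is no competing decision tree to which OSSS could be applied. Lemma~\ref{lem:overlap} takes its place.
\item {\sl Weights replace influences.} If changing $x_i$ takes $f$ from one boolean value to the other, then $\lambda_x(i)\ge1$. Weights also register coordinates whose change only breaks the promise.
\item {\sl The potential decays geometrically.} The overlap bound does not weaken as one value becomes rare. This is the source of the factor $\log(1/\eta)$.
\end{enumerate}

To prove Lemma~\ref{lem:overlap} we use the routing lemma from Turturean's proof, as presented in~\cite{BDST26}. We need it to preserve measure, which the statement there does not record. That lemma is derived from a generalization of Reimer's butterfly lemma~\cite{Rei00}, so the extra property may well be implicit in it. We claim no originality for the routing lemma, but we prove the version that we use in full. What is new is its use to produce many violations of the promise, and the theorems that follow.

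\section{Preliminaries}

Random variables are in boldface, and $\bx,\by$ are independent samples from $\mu$. We may assume that $f$ takes both boolean values. For $A\subseteq\Omega$, define
\[
\Inf_i(A)=\Pr[\bx\in A,\ \bx^{(i)}\notin A],\qquad \Inf(A)=\sum_i\Inf_i(A),
\]
where $\bx^{(i)}$ is $\bx$ with its $i$-th coordinate resampled.

\subsection{Properties of restrictions}

Conditioned on a restriction $\alpha$, the unqueried coordinates still have a product distribution. Inputs consistent with $\alpha$ differ only on those coordinates. Hence the vectors $\lambda_x$, restricted to them, are fractional certificates for the restricted function, of size at most $K$ and price at most $C$. It therefore suffices to prove overlap bounds at the empty restriction.

If $\alpha$ is unsettled, then $p_0,p_1>0$, and $p_0+p_1+u=1$ gives
\begin{equation}\label{eq:majority}
\max(p_0,p_1)\ge\tfrac{8}{17}.
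\end{equation}
Our potential is
\[
\Phi(\alpha)=\E\Big[\mathbf 1[f(\bx)=1]\sum_{i\text{ unqueried}}\lambda_{\bx}(i)\ \Big|\ \alpha\Big].
\]

\begin{fact}\label{fact:potential}
If $\alpha$ is unsettled, then $p_1\le\Phi(\alpha)\le Kp_1$. Querying coordinate $i$ lowers $\Phi$ by exactly $p_1w^1_i$ in expectation.
\end{fact}

\begin{proof}
Some $0$-input is consistent with $\alpha$, so the certificate of every consistent $1$-input has weight at least $1$ on the unqueried coordinates. It also has weight at most $K$. For the second statement, averaging $\Phi$ over the answers gives the same expectation with the term for $i$ removed.
\end{proof}

\section{Warmup}

We first treat ordinary certificates. The analysis of the strategy given here will be reused without change.

\begin{theorem}[Ordinary certificates]\label{thm:warmup}
If the certificates in Theorem~\ref{thm:main} are ordinary, then there is a strategy with error at most $8\eps+\eta$ and cost at most $2KC\ln(eK/\eta)$.
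\end{theorem}

\subsection{Proof of Theorem~\ref{thm:warmup}}

\begin{lemma}[From overlap to a strategy]\label{lem:greedy}
Suppose that $\langle w^0,w^1\rangle\ge\kappa>0$ at every unsettled restriction. Let $\rho=\kappa/(KC)$ and $B=\rho^{-1}\ln(K/\eta)$. Then $\calS_B$ has error at most $8\eps+\eta$ and cost at most $\rho^{-1}\ln(eK/\eta)$.
\end{lemma}

\begin{proof}
Suppose that $\calS_B$ queries coordinate $i$ at $\alpha$. By the choice of $i$,
\[
\kappa\le\sum_j c_jw^0_j\cdot\frac{w^1_j}{c_j}\le \frac{w^1_i}{c_i}\sum_j c_jw^0_j\le C\cdot\frac{w^1_i}{c_i}.
\]
Let $\boldsymbol\alpha'$ be the restriction after the query. Fact~\ref{fact:potential} gives
\begin{equation}\label{eq:drift}
\E[\Phi(\boldsymbol\alpha')]\le\Phi(\alpha)-\frac{\kappa c_i}{C}\,p_1\le(1-\rho c_i)\,\Phi(\alpha).
\end{equation}
Since $\Phi\ge0$ and $\Phi(\alpha)>0$, it follows that $c_i\le1/\rho$. Queries are made only while less than $B$ has been paid, so the cost is at most $B+1/\rho$, as claimed.

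Let $\spent(\alpha)$ be the price paid to reach $\alpha$. By~\eqref{eq:drift} and $(1-s)e^s\le1$, the quantity $\Phi(\alpha)e^{\rho\cdot\spent(\alpha)}$ is a supermartingale along the execution. It starts at a value of at most $K$. So the final restriction $\boldsymbol\beta$ satisfies
\[
\E\big[\Phi(\boldsymbol\beta)\,e^{\rho\cdot\spent(\boldsymbol\beta)}\big]\le K .
\]
If $\boldsymbol\beta$ is unsettled, then $\spent(\boldsymbol\beta)\ge B$ and the output is $0$, so the conditional error is $p_1\le\Phi(\boldsymbol\beta)$. These leaves contribute at most $Ke^{-\rho B}=\eta$ to the error. If $\boldsymbol\beta$ is settled, the conditional error is $\min(p_0,p_1)\le8u$. The expectation of $u$ at $\boldsymbol\beta$ is $\eps$, so these leaves contribute at most $8\eps$.
\end{proof}

It remains to bound the overlap. Given $X,Y\subseteq\Omega$, call a pair $(x,y)$ {\sl disjointly certified} if there are disjoint sets $I,J\subseteq[n]$ such that every point agreeing with $x$ on $I$ lies in $X$, and every point agreeing with $y$ on $J$ lies in $Y$.

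\begin{lemma}[Dual BKR inequality~\cite{KSS11}]
For every product distribution $\mu$, the probability that $(\bx,\by)$ is disjointly certified is at most $\mu(X\cap Y)$.
\end{lemma}

Suppose that the empty restriction is unsettled, and take $X=\{f\ne0\}$ and $Y=\{f\ne1\}$. Then $\mu(X\cap Y)=u$. A pair with $f(x)=1$, $f(y)=0$, and $\langle\lambda_x,\lambda_y\rangle=0$ is disjointly certified. For ordinary certificates this inner product is an integer, so by~\eqref{eq:majority},
\[
\langle w^0,w^1\rangle=\E\big[\langle\lambda_{\bx},\lambda_{\by}\rangle\ \big|\ f(\bx)=1,\ f(\by)=0\big]\ge1-\frac{u}{p_0p_1}\ge1-\frac18\cdot\frac{17}{8}>\frac12 .
\]
Theorem~\ref{thm:warmup} now follows from Lemma~\ref{lem:greedy} with $\kappa=\frac12$. \qed

\section{Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:overlap} and Lemma~\ref{lem:greedy} with $\kappa=1/(80K)$. To prove Lemma~\ref{lem:overlap}, we merge a $1$-input $x$ and a $0$-input $y$ whose certificates barely overlap into a point $z$ at which $f$ is undefined. The point $z$ agrees with $y$ wherever $\lambda_y$ is large, and differs from $y$ in only a few other places. Because the merge preserves measure, many such pairs give many undefined points.

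For $A\subseteq\Omega$, $x\in A$, and $y\in\Omega$, call a set $F\subseteq[n]$ {\sl safe} if every point obtained from $x$ by replacing some coordinates in $F$ with those of $y$ lies in $A$. The empty set is always safe.

\begin{lemma}[Routing; cf.~\cite{Tur26,BDST26}]\label{lem:routing}
Let $A\subseteq\Omega$, and choose a safe set $F(x,y)$ for each $(x,y)\in A\times\Omega$. There is a map $z:A\times\Omega\to A$ such that, writing $\bz=z(\bx,\by)$,
\begin{enumerate}
\item[(a)] $z(x,y)$ agrees with $y$ on $F(x,y)$;
\item[(b)] $\Pr[\bx\in A,\ \bz\in S]=\mu(A\cap S)$ for every $S\subseteq\Omega$;
\item[(c)] $\Pr[\bx\in A,\ \bz_i\ne\by_i]\le\Inf_i(A)$ for every $i$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:routing}.

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
It suffices to treat the empty restriction. The statement is symmetric in the two values, so assume that $p_1\le p_0$. Then $u<p_1/8$ and $p_0\ge8/17$.

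\medskip\noindent{\sl Step 1: A low-influence neighborhood of the $1$-inputs.} Define
\[
d(z)=\min_{x:\,f(x)=1}\lambda_x(\Delta(x,z)),\qquad A_r=\{z:d(z)<r\}.
\]
We have $d=0$ on the $1$-inputs and $d\ge1$ on the $0$-inputs. In particular $\Pr[d(\bx)<1]\le p_1+u\le\frac98p_1$.

Fix $z$, and let $x$ attain the minimum in $d(z)$. If $z'$ differs from $z$ only in coordinate $i$, then $d(z')\le d(z)+\lambda_x(i)$. So for $\boldsymbol r$ uniform in $[\frac12,1]$,
\[
\Pr_{\boldsymbol r}\big[z\in A_{\boldsymbol r},\ z'\notin A_{\boldsymbol r}\big]\le2\lambda_x(i)\cdot\mathbf 1[d(z)<1].
\]
Summing over $i$ and averaging over $z$ gives $\E[\Inf(A_{\boldsymbol r})]\le2K\cdot\frac98p_1$. Fix $r\in[\frac12,1]$ such that $A=A_r$ satisfies
\begin{equation}\label{eq:inf}
\Inf(A)\le\tfrac94Kp_1 .
\end{equation}
The set $A$ contains every $1$-input and no $0$-input.

\medskip\noindent{\sl Step 2: Merging pairs with small overlap.} Let $\theta=1/(18K)$. For a $0$-input $y$, let $H(y)=\{i:\lambda_y(i)\ge\theta\}$. Call a pair $(x,y)$ {\sl light} if
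\[
f(x)=1,\qquad f(y)=0,\qquad \lambda_x(H(y))<\tfrac12 .
\]
For a light pair, changing $x$ within $H(y)$ leaves $d$ below $\frac12\le r$, so $H(y)$ is safe. Apply Lemma~\ref{lem:routing} with $F(x,y)=H(y)$ for light pairs and $F(x,y)=\emptyset$ for all others.

Let $(x,y)$ be light and let $z=z(x,y)$. Since $z\in A$, either $f(z)=*$ or $f(z)=1$. In the second case $\lambda_y(\Delta(y,z))\ge1$. By~(a), the set $\Delta(y,z)$ avoids $H(y)$, and therefore $|\Delta(y,z)|\ge1/\theta$. We bound the first case by~(b), and the second by~(c), Markov's inequality, and~\eqref{eq:inf}:
\begin{align*}
\Pr[(\bx,\by)\text{ is light}]
&\le\Pr[\bx\in A,\ f(\bz)=*]+\Pr[\bx\in A,\ |\Delta(\by,\bz)|\ge1/\theta]\\
&\le u+\theta\cdot\Inf(A)\ \le\ \frac{p_1}8+\frac{p_1}8 .
\end{align*}

\medskip\noindent{\sl Step 3: The remaining pairs overlap.} Condition on $f(\bx)=1$ and $f(\by)=0$, an event of probability $p_0p_1$. The pair is then light with probability at most $1/(4p_0)\le17/32$. If it is not light, then $\langle\lambda_{\bx},\lambda_{\by}\rangle\ge\theta\,\lambda_{\bx}(H(\by))\ge\theta/2$. The two points remain independent under the conditioning, so
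\[
\langle w^0,w^1\rangle\ge\frac{15}{32}\cdot\frac1{36K}\ge\frac1{80K}. \qedhere
\]
\end{proof}

\subsection{Proof of the routing lemma}\label{sec:routing}

We first treat the case in which $y$ is the antipode of $x$ in a boolean cube. Here $x^{\oplus S}$ is $x$ with the bits in $S$ flipped.

\begin{lemma}\label{lem:cube}
Let $A\subseteq\zo^m$. For each $x\in A$, let $F(x)\subseteq[m]$ satisfy $x^{\oplus S}\in A$ for all $S\subseteq F(x)$. Let $b_i=|\{x\in A:x^{\oplus\{i\}}\notin A\}|$. There is a permutation $\sigma$ of $A$ such that
\begin{itemize}
\item[$\circ$] $\sigma(x)_i\ne x_i$ for all $x\in A$ and $i\in F(x)$, and
\item[$\circ$] $|\{x\in A:\sigma(x)_i=x_i\}|\le b_i$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $A$ is nonempty. We work over $\mathbb Q[t_1,\dots,t_m]$, and write $e_0,e_1$ for the standard basis vectors in two dimensions. Let
\[
Q_i=\begin{pmatrix}t_i&1\\1&-t_i\end{pmatrix},\qquad Q=Q_1\otimes\cdots\otimes Q_m .
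\]
Then $Q_i^2=(1+t_i^2)I$ and $Q(z,x)=\prod_{i:\,z_i=x_i}(-1)^{x_i}t_i$. Let $Q_A$ be the submatrix of $Q$ with rows and columns in $A$.

\medskip\noindent{\sl Factoring $\det Q_A$.} This determinant has degree at most $|A|$ in each $t_i$. It is nonzero, because only the identity permutation contributes to the monomial $\prod_it_i^{|A|}$.

Let $g_i$ be the number of cube edges in direction $i$ with both ends in $A$, so that $|A|=2g_i+b_i$. Let $\{x,x'\}$ be such an edge, with $x_i=0$. Since $Q_ie_1+t_iQ_ie_0=(1+t_i^2)e_0$, adding $t_i$ times column $x$ to column $x'$ makes the latter divisible by $1+t_i^2$. The $g_i$ edges are disjoint, so $(1+t_i^2)^{g_i}$ divides $\det Q_A$. These divisors are coprime for different $i$. Therefore
\begin{equation}\label{eq:factor}
\det Q_A=R\cdot\prod_i(1+t_i^2)^{g_i},\qquad R\ne0,\qquad \deg_{t_i}R\le b_i\ \text{ for all } i .
\end{equation}

\medskip\noindent{\sl Changing basis.} For $x\in A$, let $v_x$ be the tensor product whose $i$-th factor is
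\[
Q_ie_{1-x_i}=e_{x_i}\pm t_ie_{1-x_i}\quad\text{if }i\in F(x),\qquad\qquad e_{x_i}\quad\text{if }i\notin F(x).
\]
The vector $v_x$ is supported on $\{x^{\oplus S}:S\subseteq F(x)\}\subseteq A$, and at $t=0$ it is the indicator of $x$. So the $A\times A$ matrix $V$ with columns $v_x$ has a determinant with constant term $1$.

The $i$-th factor of $Qv_x$ is $(1+t_i^2)e_{1-x_i}$ if $i\in F(x)$, and $Q_ie_{x_i}$ otherwise. As each $v_x$ is supported in $A$, we get $Q_AV=UD$. Here $D$ is diagonal with entries $\prod_{i\in F(x)}(1+t_i^2)$, and for $z,x\in A$,
\[
U(z,x)=\begin{cases}Q(z,x)&\text{if }z_i\ne x_i\text{ for all }i\in F(x),\\0&\text{otherwise.}\end{cases}
\]
Taking determinants and using~\eqref{eq:factor},
\[
\det U\cdot\det D=R\cdot\det V\cdot\prod_i(1+t_i^2)^{g_i}.
\]
Every factor other than $\det U$ and $R$ has constant term $1$. Hence $\det U$ and $R$ have the same homogeneous part of lowest degree. In particular, $\det U$ contains a monomial $\prod_it_i^{a_i}$ with $a_i\le b_i$ for all $i$.

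\medskip\noindent{\sl Extracting the permutation.} Each entry of $U$ is zero or a signed monomial. So some permutation $\sigma$ of $A$ has $\prod_{x\in A}U(\sigma(x),x)=\pm\prod_it_i^{a_i}$. All these entries are nonzero, which gives the first property. The exponent $a_i$ counts the points with $\sigma(x)_i=x_i$, which gives the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:routing}]
Put two pairs $(x,y)$ in the same class if they have the same unordered pair $\{x_i,y_i\}$ in every coordinate. A class whose pairs differ in $m$ coordinates is a copy of $\zo^m$: we choose $x$, and $y$ is its antipode. The distribution $\mu\otimes\mu$ gives equal mass to all pairs in a class.

In each class, apply Lemma~\ref{lem:cube} to the points $x$ that lie in $A$, with the sets $F(x,y)\cap\Delta(x,y)$. Set $z(x,y)=\sigma(x)$. Outside $\Delta(x,y)$, the points $x$, $y$, and $z$ agree. Inside it, $z_i\ne x_i$ is equivalent to $z_i=y_i$. This gives~(a). Property~(b) holds because $\sigma$ permutes points of equal mass within each class. Finally, summing the second property of $\sigma$ over the classes bounds $\Pr[\bx\in A,\ \bz_i\ne\by_i]$ by the probability that $\bx\in A$ and that replacing $\bx_i$ with $\by_i$ leaves $A$. This probability is $\Inf_i(A)$.
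\end{proof}

\subsection{From verifiers to certificates}\label{sec:verifiers}

\begin{proof}[Proof of Corollary~\ref{cor:proofs}]
The conversion is standard; see~\cite{Aar08}. Let $f(x)=b$, and fix a strategy for the provers that $V_b$ accepts at $x$ with probability at least $0.6$. With this strategy hardwired, the whole interaction is a $T$-query algorithm. On any $y$ with $f(y)=1-b$ it accepts with probability at most $\frac13$, a drop of more than $\frac14$.

If $V_b$ is classical, let $W(i)$ be the probability that this algorithm queries $i$ on input $x$. The executions on $x$ and $y$ coincide unless $\Delta(x,y)$ is queried, so $W(\Delta(x,y))\ge\frac14$. Thus $\lambda_x=4W$ is a fractional certificate of size at most $4T$.

If $V_b$ is quantum, purify the algorithm. Let $W_s(i)$ be the squared amplitude on coordinate $i$ in its $s$-th query on input $x$, and let $W=\sum_sW_s$. By the hybrid argument~\cite{BBBV97} and Cauchy--Schwarz, the final states satisfy
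\begin{equation}\label{eq:hybrid}
\|\psi_x-\psi_y\|\le2\sum_{s=1}^T\sqrt{W_s(\Delta(x,y))}\le2\sqrt{T\cdot W(\Delta(x,y))}.
\end{equation}
The left side bounds the difference in acceptance probabilities. Thus $\lambda_x=64\,TW$ is a fractional certificate of size at most $64T^2$.

In both cases, apply Theorem~\ref{thm:main} with unit prices and $C=K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oracle}]
On an input $v$ of length $\ell$, the algorithm reads the first $\ell$ bits of $O$ in a fixed enumeration. It then runs the strategy of Corollary~\ref{cor:proofs} for the resulting restriction of $f_v$, with $\eta=4^{-\ell-1}$. This takes $\poly(\ell)$ queries.

Averaging over the first $\ell$ bits, the error on $v$ is at most $8\eps_v+4^{-\ell-1}$. Under the hypothesis of~(ii) these bounds have a finite sum over $v$, and the Borel--Cantelli lemma gives~(ii).

For~(i), let $u_\ell$ be the probability that $O\notin G$ given the first $\ell$ bits. Given those bits, $f_v$ is undefined with probability at most $u_\ell$. So for every $v$ of length $\ell$,
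\[
\Pr[O\in G\text{ and the algorithm errs on }v]\le\E\big[\min(8u_\ell+4^{-\ell-1},\ 1-u_\ell)\big].
\]
By L\'evy's zero--one law, $u_\ell$ tends almost surely to $0$ or $1$, so the right side tends to $0$. Averaging over $v\sim\mathcal D_\ell$ and applying Fatou's lemma gives~(i).
\end{proof}

\begin{remark}[Simulating quantum algorithms]\label{rem:AA}
Let $p(x)$ be the acceptance probability of a $T$-query quantum algorithm, and let $1/\gamma\ge2$ be an integer. For $1\le j\le1/\gamma$, let $f_j(x)$ be $1$ if $p(x)\ge j\gamma$, be $0$ if $p(x)\le(j-1)\gamma$, and be undefined otherwise. By~\eqref{eq:hybrid}, $f_j$ has certificates of size $O(T^2/\gamma^2)$. The sets on which the $f_j$ are undefined are disjoint. So the strategies $\calS_j$ given by Theorem~\ref{thm:main} with $\eta=\gamma$ have errors summing to at most $9$. Hence $\E|\gamma\sum_j\calS_j(\bx)-p(\bx)|\le10\gamma$, with $\poly(T/\gamma)$ queries in total. This is not an independent proof of Turturean's theorem, since it uses routing.
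\end{remark}

\section{Lower bounds and the limits of our analysis}

\subsection{Proof of Claim~\ref{claim:error}}

The input consists of a bit $s$, equal to $1$ with probability $2\eps$, and two blocks of $m$ bits, numbered $0$ and $1$. Each bit in a block equals $1$ with probability $1-2^{-1/m}\le1/m$, so each block is nonzero with probability $\frac12$. If $s=0$, let $f=0$. If $s=1$, let $f=b$ when block $b$ is the only nonzero block, and let $f=*$ otherwise. Then $f$ is undefined with probability $\eps$. An input with $s=0$ is certified by $s$. A defined input with $s=1$ is certified by $s$ together with one nonzero bit of a block. So $K=2$.

Follow a $q$-query strategy along the path on which $s=1$ and every other answer is $0$, and let $b$ be its output. Given $s=1$, we have $f=1-b$ with probability $\frac14$, and the strategy leaves this path with probability at most $q/m$. Its error is therefore at least $2\eps(\frac14-\frac qm)$. \qed

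\subsection{Proof of Claim~\ref{claim:cost}}

On uniform $x\in\{\pm1\}^n$, let $f(x)$ be $1$ if $\sum_ix_i\ge\delta\sqrt n$, be $0$ if $\sum_ix_i\le-\delta\sqrt n$, and be undefined otherwise. By the central limit theorem, $\eps\le\delta$ for large $n$. Inputs with opposite values differ in at least $\delta\sqrt n$ coordinates. So the constant vector with entries $1/(\delta\sqrt n)$ is a certificate of size $K=\sqrt n/\delta$.

Pad a strategy with at most $n/2=\delta^2K^2/2$ queries so that it makes exactly $n/2$. Its answers are $n/2$ independent signs. By Chebyshev's inequality, their sum has absolute value at most $\sqrt n$ with probability at least $\frac12$. Given the answers, the unread coordinates are $n/2$ independent signs as well. For large $n$, with probability at least $0.002$ their sum has absolute value at least $2\sqrt n$ and the sign that contradicts the output. When both events occur, $f$ is defined and the strategy is wrong. Its error is therefore at least $10^{-3}$. \qed

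\end{document}
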